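\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{corollary}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theo]{Example}

\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\renewcommand{\gg}{\mathfrak g}
\newcommand{\hh}{\mathfrak h}
\newcommand{\kk}{\mathfrak k}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\Int}{\mathrm{Int}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\lind}{\widetilde{\mathrm{Tens}}}

\begin{document}

\title[A basis theorem for integrable modules]{A Hilbert basis theorem for integrable $sl(\infty)$-, $o(\infty)$-, $sp(\infty)$-modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{Primary 17B65, 17B10; Secondary 13E05, 12H05}

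\keywords{Locally finite Lie algebra, integrable module, highest weight module, topological noetherianity, Ritt--Raudenbush theorem.}


\begin{abstract}
Let $M$ be an integrable $sl(\infty)$-, $o(\infty)$- or $sp(\infty)$-module. Its algebraic dual $M^*$ is called noetherian if the invariant Zariski closed subsets of $M^*$ satisfy the descending chain condition. Assuming that $M$ has finite length and that its simple subquotients are highest weight modules, we prove that $M^*$ is noetherian if and only if $M^*$ is integrable.

We establish noetherianity for the larger class of admissible modules, and also for the infinite powers $(M^*)^{\NN}$ up to permutation of the factors. Over $\CC$, this contains the known noetherianity theorems for polynomial functors, tensor modules, the infinite wedge and the half-spin modules. It also proves Danelon's conjecture on powers of half-spin varieties. The main tool is a Ritt--Raudenbush theorem for filtered modules over an arbitrary Lie algebra.
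\end{abstract}

\maketitle

\section{Introduction}

The invariant theory of a finite-dimensional module $M$ over a semisimple Lie algebra rests on two facts: Weyl's semisimplicity theorem, and Hilbert's basis theorem for the algebra $\Sym(M)$ of polynomial functions on $M^*$. In [PS], Penkov and Serganova looked for categories of integrable modules over $\gg=sl(\infty),o(\infty),sp(\infty)$ which can take the place of the finite-dimensional ones. They extended Weyl's theorem to modules with finite-dimensional weight spaces, and they determined the modules $M$ for which $M^*$ is again integrable. The present paper is about Hilbert's theorem. It turns out that, for highest weight modules, their integrability condition is exactly what this theorem requires.

We consider Hilbert's theorem in its geometric form. Call $M^*$ \emph{noetherian} if every descending chain of invariant Zariski closed subsets of $M^*$ stabilizes. This means that every invariant system of polynomial equations on $M^*$ has the same solutions as the translates of a finite subsystem.

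Draisma [Dr2] proved that $M^*$ is noetherian for a polynomial representation $M$ of finite length. Eggermont and Snowden [ES] extended this to subquotients of finite sums of the modules $V^{\otimes p}\otimes V_*^{\otimes q}$, and raised the problem of going further. Two modules of a different nature have since been treated by special arguments: the infinite wedge, by Nekrasov [N] following [DE], and the half-spin module, in [CDEST]. These are single multiplicity-free modules of level one. As far as we know, the problem was open for all higher levels, for the fundamental $sp(\infty)$-module attached to the Lagrangian Grassmannian, and even for a direct sum of two half-spin modules.

Our first main result, Theorem \ref{main}, solves the problem for all highest weight modules and their finite extensions. \emph{If an integrable module $M$ has finite length and its simple subquotients are highest weight modules, then $M^*$ is noetherian if and only if $M^*$ is integrable.} Different subquotients may refer to different Cartan and Borel subalgebras, and $M$ need not be a weight module. The ``if'' part is proved in Section 4 for a larger class, which we call admissible modules. Their definition is modelled on Olshanski's admissible representations [O] and on the large annihilator condition of [DPS].

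Our second main result, Theorem \ref{powers}, concerns infinite powers. \emph{For every admissible $M$, the space $(M^*)^\NN$ is noetherian under the joint action of $\gg$ and the infinite symmetric group.} This was known for polynomial representations [CDDEF] and for the modules of [ES], see [Da]. For the half-spin module it is conjectured in [Da].

None of these earlier noetherianity theorems is used in our proofs. We regard $\Sym(M)$ as an algebra of differential polynomials, the derivations being the elements of $\gg$. In Section 3 we extend the basis theorem of Ritt and Raudenbush [R], [Ko] so as to reduce the problem to a linear one about an associated graded space $\gr M$. Differential algebra was applied earlier to the adjoint module of certain graded Lie algebras by Petukhov and Sierra [PeS] and by Le\'on S\'anchez and Sierra [LS]. In Section 4 we show that, for a suitable filtration, integrability forces all permanents of a fixed size to vanish in $\gr M$. Classical invariant theory and Higman's lemma then solve the linear problem. The method needs characteristic zero, and it concerns radical ideals only.

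\section{Basic definitions}

We work over $\CC$, and $\NN=\{1,2,\dots\}$. Outside Section 3, $\gg$ is one of the Lie algebras $sl(\infty),o(\infty),sp(\infty)$, realized as follows. Let $V$ and $V_*$ be countable-dimensional spaces with a non-degenerate pairing $\langle\cdot,\cdot\rangle$. Then $V\otimes V_*$ is an associative algebra with product
\begin{equation}\label{product}
(v\otimes w)(v'\otimes w')=\langle v',w\rangle\, v\otimes w',
\end{equation}
and $sl(\infty)$ is the kernel of the pairing. For $o(\infty)$ (respectively, $sp(\infty)$) we have $V_*=V$, the pairing is symmetric (respectively, antisymmetric), and $\gg$ is spanned by the elements $v\otimes w-w\otimes v$ (respectively, $v\otimes w+w\otimes v$).

A $\gg$-module is \emph{integrable} if its restriction to each finite-dimensional semisimple subalgebra is a sum of finite-dimensional modules. Such modules form the category $\Int_\gg$. Let $\gg=\bigcup_n\gg_n$ be any exhaustion by finite-dimensional semisimple subalgebras, and let $M\in\Int_\gg$. By [PS, Lemma 4.1],
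\begin{equation}\label{crit}
M^*\in\Int_\gg\iff M\text{ has finitely many $\gg_n$-isotypic components for each }n.
\end{equation}

A subset of $M^*$ is \emph{closed} if it is the zero set of a subset of $\Sym(M)$. A closed subset is \emph{invariant} if its ideal is $\gg$-stable. Equivalently, it is stable under the simply connected groups $G_n$ with Lie algebras $\gg_n$. We call $M^*$ \emph{noetherian} if the invariant closed subsets satisfy the descending chain condition. This property passes from $M$ to its subquotients: the dual of a quotient is an invariant closed subspace of $M^*$, and the dual of a submodule is the image of $M^*$ under a continuous equivariant surjection.

Choose a basis of $V$ of the following kind. For $sl(\infty)$ it is a basis $\{e_i\}_{i\in\NN}$ whose dual system is a basis of $V_*$. For $o(\infty)$ and $sp(\infty)$ it is a hyperbolic basis $\{e_{\pm i}\}_{i\in\NN}$, possibly with one more vector $e_0$ in the orthogonal case. The basis determines a Cartan subalgebra $\hh$, subalgebras $\gg_n$ supported on the $e_i$ with $|i|\le n$ (we take $n\geq 3$), and $\hh_n=\hh\cap\gg_n$. An integral weight is a sequence $\lambda=(\lambda_i)_{i\in\NN}$ of integers, or possibly of elements of $\frac12+\ZZ$ if $\gg=o(\infty)$. For $sl(\infty)$ it is taken modulo constant sequences. In the other two cases we arrange that $\lambda_i\geq0$ by interchanging the lines $\CC e_i$ and $\CC e_{-i}$ where necessary.

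Let $L_n(\lambda)$ be the simple finite-dimensional $\gg_n$-module with an extremal vector $v_\lambda$ of weight $\lambda|_{\hh_n}$, and let $L(\lambda)=\varinjlim L_n(\lambda)$, the vectors $v_\lambda$ being identified. A total order on $\NN$ along which $\lambda$ is non-increasing defines a Borel subalgebra for which $v_\lambda$ is a highest weight vector. By a \emph{highest weight module} we mean a module $L(\lambda)$, for some basis and some $\lambda$. We call $\lambda$ \emph{bounded} if it takes finitely many values. The simple tensor modules are the $L(\lambda)$ with $\lambda_i=0$ for almost all $i$, see [PSt].

Let $E$ be a space with an orthonormal basis $u_2,u_3,\dots$; starting at $2$ will be convenient in Section 4. The Lie algebra $o(E)$ is spanned by the operators $\kappa_{ab}$, $a>b$, where $\kappa_{ab}u_b=u_a$, $\kappa_{ab}u_a=-u_b$, and $\kappa_{ab}$ kills the other basis vectors. Consider decompositions
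\begin{equation}\label{dec}
V=V^0\oplus(Q\otimes E),\qquad V_*=V^0_*\oplus(Q_*\otimes E)
\end{equation}
with $V^0,V^0_*,Q,Q_*$ finite-dimensional. We require the pairing to be the direct sum of a pairing $V^0\times V_*^0\to\CC$ and of the tensor product of a pairing $Q\times Q_*\to\CC$ with the form on $E$. For $o(\infty)$ and $sp(\infty)$ the two decompositions must coincide. The subalgebra $\kk=1\otimes o(E)\subset\gg$ is then called \emph{large}. Moving finitely many of the spaces $Q\otimes u_i$ into $V^0$, doing the same in $V_*$, and renumbering, we get a smaller large subalgebra. We refer to this as \emph{shrinking} $\kk$.

A module $M\in\Int_\gg$ is \emph{admissible} if it has a finite chain of submodules in which each successive quotient is generated by a vector annihilated by some large subalgebra.

\begin{example}\label{adm}
a) If $\lambda$ is bounded, then $L(\lambda)$ is admissible. Indeed, enumerate each of the infinite level sets of $\lambda$ by $2,3,\dots$. These sets are finite in number and cover all but finitely many indices, so we obtain decompositions (\ref{dec}). Each $\kappa_{ab}$ is a sum of root vectors for roots $\varepsilon_i-\varepsilon_j$ with $\lambda_i=\lambda_j$. Hence $\kk v_\lambda=0$.

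b) The infinite wedge is the $sl(\infty)$-module $L(\lambda)$, where $\lambda$ takes each of the two values $0,1$ infinitely often. The half-spin module is $L(\frac12,\frac12,\dots)$.

c) Let $\lambda^1,\dots,\lambda^p$ be bounded weights of the same Cartan subalgebra. Every finitely generated submodule of $L(\lambda^1)\otimes\dots\otimes L(\lambda^p)$ is admissible. To see this, argue as in a) with the common refinement of the partitions into level sets, and shrink $\kk$.
\end{example}

\section{A basis theorem for filtered modules}

In this section $\gg$ is an arbitrary Lie algebra. A \emph{$\gg$-algebra} is a commutative $\CC$-algebra on which $\gg$ acts by derivations. A \emph{$\gg$-ideal} is a $\gg$-stable ideal, and $\{F\}$ denotes the smallest radical $\gg$-ideal containing a set $F$. A $\gg$-algebra is \emph{radically noetherian} if its radical $\gg$-ideals satisfy the ascending chain condition. Equivalently, each of them is of the form $\{F\}$ with $F$ finite. A subscript $h$ denotes localization at the powers of $h$.

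Let $W=\bigoplus_{n\geq0}W_n$ with $\dim W_n<\infty$, and let $D$ be a set of homogeneous operators of positive degree on $W$. For a commutative $\CC$-algebra $A$, a \emph{$D$-submodule} of $A\otimes W$ is a graded $A$-submodule stable under $1\otimes D$. We call $(W,D)$ \emph{generically noetherian} if, for every domain $A$ and every $D$-submodule $N\subset A\otimes W$, there is $0\ne h\in A$ such that $N_h$ is finitely generated as a $D$-submodule of $A_h\otimes W$ and $(A_h\otimes W)/N_h$ is a projective $A_h$-module. This property passes to quotients of $W$ by graded $D$-stable subspaces, and it is preserved when $D$ is enlarged.

Let $0=M_{-1}\subset M_0\subset M_1\subset\dots$ be an exhaustive filtration of a $\gg$-module $M$ by finite-dimensional subspaces. Suppose that $\delta\in\gg$ and $d\geq1$ satisfy $\delta M_n\subset M_{n+d}$ for all $n$. Then the pair $(\delta,d)$ induces an operator $\bar\delta$ of degree $d$ on $\gr M$, its \emph{symbol}. The filtration is a \emph{Ritt filtration} if $\gr M$ is generically noetherian with respect to the set $D$ of all symbols. A \emph{Ritt module} is a $\gg$-module with a finite chain of submodules whose successive quotients admit Ritt filtrations.

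\begin{theo}\label{basis}
Let $M$ be a Ritt module, $R$ a $\gg$-algebra, and $S=R\otimes\Sym(M)$.

a) If $R$ is radically noetherian, then so is $S$.

b) For every prime $\gg$-ideal $P\subset S$ there is $h\notin P$ such that $(S/P)_h$ is flat over $R/(P\cap R)$.
\end{theo}

The proof rests on two lemmas. The first collects standard facts of differential algebra.

\begin{lemma}\label{raud}
Let $S$ be a $\gg$-algebra.

a) The radical of a $\gg$-ideal is a $\gg$-ideal. Every radical $\gg$-ideal is an intersection of prime $\gg$-ideals.

b) Suppose that for each prime $\gg$-ideal $P$ there are a finite set $F\subset P$ and $h\notin P$ with $hP\subset\{F\}$. Then $S$ is radically noetherian.
\end{lemma}

\begin{proof}
In characteristic zero, a derivation which preserves an ideal preserves its radical. Next, let $I$ be a radical $\gg$-ideal, $sf\in I$ and $\delta\in\gg$. Then $s^2\delta(f)=s\delta(sf)-sf\delta(s)\in I$, so $s\delta(f)\in I$. Thus $(I:s)$ is again a radical $\gg$-ideal. The remaining claims hold for any family of radical ideals which is closed under intersections, unions of chains and the operations $I\mapsto(I:s)$; see [Ko, Chapter 0, \S\S7--9] or [LS, Section 2].
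\end{proof}

\begin{lemma}\label{elim}
Let $M$ be a $\gg$-module with a Ritt filtration. Let $S=R\otimes\Sym(M)$ carry a $\gg$-algebra structure such that $R$ is $\gg$-stable and $\delta(1\otimes m)-1\otimes\delta m\in R$ for $\delta\in\gg$, $m\in M$. Let $P\subset S$ be a prime $\gg$-ideal. Then there are a finite set $F\subset P$ and $h\notin P$ such that the ideal $P_h$ is generated by $P\cap R$ and $U(\gg)F$, and $(S/P)_h$ is flat over $R/(P\cap R)$.
\end{lemma}

\begin{proof}
Put $S_n=R\otimes\Sym(M_n)$. Then $S_n=S_{n-1}[Y_n]$, where $Y_n\subset M_n$ lifts a basis of $\gr_nM$. Let $B_n$ be the image of $S_n$ in $S/P$, and let $K_n\subset K$ be the fraction fields of $B_n\subset S/P$. For $f\in S_n$ set
$$d_nf=\sum_{y\in Y_n}\Big(\frac{\partial f}{\partial y}\bmod P\Big)\otimes\bar y\ \in\ B_n\otimes\gr_nM.$$
Let $T_n\subset K\otimes\gr_nM$ be the $K$-span of $d_n(P\cap S_n)$. In characteristic zero the transcendence degree of $K_n$ over $K_{n-1}$ is the dimension of $\Omega_{K_n/K_{n-1}}$. Hence
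\begin{equation}\label{trdeg}
\operatorname{tr.deg}(K_n/K_{n-1})=\dim\gr_nM-\dim_KT_n.
\end{equation}

Let $u=\delta_l\cdots\delta_1$ with $l\geq1$, where the $\delta_j$ have symbols of total degree $d$, and put $\bar u=\bar\delta_l\cdots\bar\delta_1$. For $f\in S_n$ we have
\begin{equation}\label{sep}
u(f)\in\sum_{y\in Y_n}\frac{\partial f}{\partial y}\cdot uy+S_{n+d-1},
\end{equation}
where $uy\in M_{n+d}$ is computed in $M$. For $l=1$ this is the chain rule, because $\delta_1S_{n-1}$ and $S_n$ lie in $S_{n+d-1}$. The general case follows by applying the case $l=1$ repeatedly. Thus $u(f)$ has degree at most one in the variables $Y_{n+d}$, and $d_{n+d}(u(f))=\bar u\,d_nf$. In particular, $T=\bigoplus T_n$ is a $D$-submodule of $K\otimes\gr M$.

Generic noetherianity over the field $K$ shows that $T$ is generated by finitely many elements $t_j=d_{n_j}f_j$ with $f_j\in P\cap S_{n_j}$. Fix $p\geq0$ with $p\geq n_j$ for all $j$, and put $A=B_p$. Let $N\subset A\otimes\gr M$ be the $D$-submodule generated by the $t_j$, so that $KN=T$. Choose $h\in S_p\setminus P$ such that each $(N_n)_h$ is a direct summand of $A_h\otimes\gr_nM$.

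Let $n>p$ and $A'=(B_{n-1})_h$. The $A$-module $N_n$ is spanned by the elements $\bar ut_j$ of degree $n$, with $u$ as above. Let $\Lambda\subset A'[Y_n]$ be the $A'$-span of the images of the corresponding elements $u(f_j)\in P$. By (\ref{sep}), $\Lambda$ consists of polynomials of degree at most one. It contains no non-zero constant, since it maps to zero in $(B_n)_h\supset A'$. So taking linear parts identifies $\Lambda$ with the direct summand $A'N_n$ of $A'\otimes\gr_nM$, which has rank $\dim_K T_n$. After a translation of the variables we get
$$A'[Y_n]/(\Lambda)\simeq\Sym_{A'}\big((A'\otimes\gr_nM)/A'N_n\big).$$
This is the symmetric algebra of a projective module. It is a domain, it is flat over $A'$, and by (\ref{trdeg}) it has the same transcendence degree over $A'$ as its quotient $(B_n)_h$. Therefore it equals $(B_n)_h$. By induction on $n$, the ideal $P_h$ is generated by $P\cap S_p$ and the spaces $U(\gg)f_j$, and $(S/P)_h$ is flat over $(B_p)_h$.

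It remains to treat $S_p=R[y_1,\dots,y_q]$. Let $A_i$ be the image of $R[y_1,\dots,y_i]$ in $S/P$. If the kernel of $A_{i-1}[y_i]\to A_i$ is non-zero, take in it a non-zero polynomial $g_i$ of least degree, with leading coefficient $a_i$. Division with remainder shows that, once $a_i$ is inverted, the kernel is generated by $g_i$ and $A_i$ is free over $A_{i-1}$. Multiply $h$ by lifts of all these $a_i$, and let $F$ consist of the $f_j$ and of lifts of the $g_i$. Then $F$ and $h$ are as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{basis}]
We use induction on the length of the chain of submodules. Let $M'$ be its penultimate term and $R'=R\otimes\Sym(M')$. A linear splitting of $M\to M/M'$ identifies $S$ with $R'\otimes\Sym(M/M')$, and the hypotheses of Lemma \ref{elim} hold over $R'$. For a prime $\gg$-ideal $P$ take $F$ and $h$ as in that lemma.

In a), $P\cap R'=\{F'\}$ for a finite set $F'$ by induction. Every $f\in P$ satisfies $h^lf\in\{F\cup F'\}$ for some $l$, hence $hf\in\{F\cup F'\}$. Now Lemma \ref{raud} b) applies. Part b) follows from the induction hypothesis for $P\cap R'$ and the transitivity of flatness.
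\end{proof}

\begin{example}
For polynomial representations the classical Ritt--Raudenbush theorem is already enough. Identify $V$ with $\CC[t]$, and let $p_j$ be multiplication by $t^j$. On each finite-dimensional subspace of $V$ the operator $p_j$ agrees with an element of $sl(\infty)$. So every $sl(\infty)$-ideal of $\Sym(V^{\otimes d})$ is stable under the commuting derivations $p_1,\dots,p_d$. They act on $V^{\otimes d}=\CC[t_1,\dots,t_d]$ as power sums, and make it a free $\CC[p_1,\dots,p_d]$-module of rank $d!$. Hence $\Sym(V^{\otimes d})$ is an algebra of differential polynomials in $d!$ unknowns, and its radical differential ideals satisfy the ascending chain condition. This gives the theorem of [Dr2] over $\CC$.
\end{example}

\section{On the noetherianity of $M^*$ for admissible $M\in\Int_\gg$}

\begin{theo}\label{admth}
Every admissible module $M$ is a Ritt module. Consequently $\Sym(M)$ is radically noetherian and $M^*$ is noetherian.
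\end{theo}

The second sentence follows from the first by Theorem \ref{basis} a). To prove the first, it suffices to construct a Ritt filtration on an integrable module $M=U(\gg)m$, where $m$ is annihilated by a large subalgebra $\kk$. We fix such $M$, $m$ and $\kk$, put $r=\dim Q$, and begin with three lemmas.

Call a pair $(v,w)\in V\times V_*$ \emph{null} if $\langle v,w\rangle=0$ and, for $\gg=o(\infty),sp(\infty)$, also $\langle v,v\rangle=\langle w,w\rangle=0$. For a null pair let $\theta(v,w)$ be $v\otimes w$, $v\otimes w-w\otimes v$ or $v\otimes w+w\otimes v$, according as $\gg=sl(\infty)$, $o(\infty)$ or $sp(\infty)$. This element lies in $\gg$ and has square zero in $V\otimes V_*$.

\begin{lemma}\label{nilp}
There is $k\geq1$ such that $\theta(v,w)^{k+1}m=0$ for all null pairs $(v,w)$.
\end{lemma}

\begin{proof}
Let $E_0\subset E$ be the span of the first $4r$ basis vectors, and let $\mathfrak f\subset\gg$ be the finite-dimensional classical subalgebra supported on $V^0\oplus(Q\otimes E_0)$. Choose $k\geq1$ with $k+1\geq\dim U(\mathfrak f)m$.

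The components of $v$ and $w$ in $Q\otimes E$ and $Q_*\otimes E$ involve a subspace of $E$ of dimension at most $2r$. It lies in a non-degenerate subspace of dimension $4r$. By Witt's theorem the latter is carried onto $E_0$ by some $g\in SO(E')$, where $E'$ is spanned by sufficiently many basis vectors. A lift of $g$ to $Spin(E')$ acts on $M$, fixes $m$, and conjugates $\theta(v,w)$ to a nilpotent element of $\mathfrak f$. The $(k+1)$-st power of such an element annihilates $U(\mathfrak f)m$.
\end{proof}

For $k$ as above, and for indices $i_0,\dots,i_k,j_0,\dots,j_k\geq2$ which need not be distinct, consider the \emph{permanent}
\begin{equation}\label{perm}
\sum_{\sigma}x_{i_0j_{\sigma(0)}}\cdots x_{i_kj_{\sigma(k)}}\in\CC[x_{ij}\,|\,i,j\geq2],
\end{equation}
where $\sigma$ runs over the permutations of $\{0,\dots,k\}$. The next lemma is classical.

\begin{lemma}\label{fft}
The map $x_{ij}\mapsto\sum_{c=1}^k\xi_{ci}\eta_{cj}$ identifies the quotient of $\CC[x_{ij}]$ by the permanents (\ref{perm}) with the algebra of $GL(k)$-invariants in the exterior algebra
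$$\Lambda[\xi_{ci},\eta_{cj}]=\Lambda\big((\CC^k\otimes E)\oplus((\CC^k)^*\otimes E)\big).$$
\end{lemma}

\begin{proof}
We may replace $E$ by a finite-dimensional space. The map is $GL(E)\times GL(E)$-equivariant. Its image is the whole algebra of invariants, since by the first fundamental theorem [Ho, Theorem 2] this algebra is generated by its quadratic elements. By the Cauchy formulas, the source is $\bigoplus_\nu S_\nu E\otimes S_\nu E$, where $\nu$ runs over all partitions, and the algebra of invariants is the same sum over the partitions with $\nu_1\leq k$. So the kernel is the sum over $\nu_1>k$. The ideal generated by the summand of $\nu$ is the sum of the summands of all partitions containing $\nu$, see [DEP, Theorem 4.1]. Hence the kernel is generated by $S^{k+1}E\otimes S^{k+1}E$, which is the span of the permanents.
\end{proof}

Let now $\cB$ be a free supercommutative algebra whose generators are finitely many even variables of positive degree, together with finitely many sequences $(t_{c,i})_{i\geq2}$. We assume that the parity of $t_{c,i}$ and the number $\deg t_{c,i}-i\geq0$ depend only on $c$. For $a>b$ let $\partial_{ab}$ be the even derivation which sends each $t_{c,b}$ to $t_{c,a}$ and kills the other variables. It has degree $a-b$.

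\begin{lemma}\label{higman}
Let a reductive group $H$ act on $\cB$ by linear substitutions of the variables which preserve degree and parity and commute with all $\partial_{ab}$. Let $D$ consist of the $\partial_{ab}$ and of the left multiplications by homogeneous elements of $\cB^H$ of positive degree. Then $(\cB^H,D)$ is generically noetherian.
\end{lemma}

\begin{proof}
We adapt the Gr\"obner basis argument of [C], [AH], [HS], and then use the Reynolds operator as in [Dr1].

Assume first that $H=1$. The \emph{content} of a monomial is the sequence $w=(w_i)$, where $w_i$ is the number of its factors of the form $t_{c,i}$. Order contents by comparing them at the largest index where they differ. Order monomials first by content, and then by the exponent of the largest variable where they differ. Here the $t_{c,i}$ are ordered by $i$ and then by $c$, and the remaining variables are smallest. This order is preserved by multiplication, as long as the products are non-zero. It is also preserved by the substitution $t_{c,i}\mapsto t_{c,\pi(i)}$ for any strictly increasing map $\pi$ of $\{2,3,\dots\}$ to itself.

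Write $\mu\preceq\mu'$ if $\pi(\mu)$ divides $\mu'$ for some such $\pi$. Apart from the exponents of finitely many variables, a monomial is a finite word whose $i$-th letter is the vector of exponents of the $t_{c,i}$. By the lemmas of Dickson and Higman [Hi], $\preceq$ is a well-quasi-order. That is, every set of monomials contains a finite subset which has an element below each member of the set.

Let $f\in A\otimes\cB$ be homogeneous with leading term $a\mu$, and let $\mu\preceq\mu'$ by means of $\pi$. We claim that the $D$-submodule generated by $f$ contains a homogeneous element with leading term $a\mu'$. Let $w$ be the content of $\mu$. Apply to $f$ the operators $\partial_{\pi(i),i}^{w_i}/w_i!$ for those $i$ with $w_i>0$ and $\pi(i)>i$, in decreasing order of $i$. On monomials of content $w$ their product acts as the substitution $\pi$. It shifts all contents by the same vector, so it sends monomials of content smaller than $w$ to combinations of monomials of content smaller than that of $\pi(\mu)$. The result therefore has leading term $a\pi(\mu)$. Multiplying it by a monomial and a sign proves the claim.

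Let $N$ be a $D$-submodule, and let $\mathcal L$ be the set of leading monomials of its non-zero homogeneous elements. Choose finitely many homogeneous $f_j\in N$ with leading terms $a_j\mu_j$ such that each element of $\mathcal L$ lies above some $\mu_j$. Put $h=\prod a_j$, and let $N'\subset N_h$ be the $D$-submodule of $A_h\otimes\cB$ generated by the $f_j$. By the claim, $A_h\otimes\cB$ is the sum of $N'$ and the $A_h$-span of the monomials outside $\mathcal L$. This span meets $N_h$ trivially. Hence $N_h=N'$, and the quotient by $N_h$ is free.

Now let $H$ be arbitrary, and let $N\subset A\otimes\cB^H$ be a $D$-submodule. Apply the above to the $H$-stable left ideal $\tilde N=(A\otimes\cB)N$. We get $h$ such that $(A_h\otimes\cB)/\tilde N_h$ is free. Moreover, $\tilde N_h$ is generated as a left ideal by the iterated $\partial_{ab}$-derivatives of finitely many elements, and these may be taken in $N$. The Reynolds operator is linear over $A_h\otimes\cB^H$ and maps $\tilde N_h$ onto $N_h$. So the same elements generate $N_h$ as a $D$-submodule. Finally, $(A_h\otimes\cB^H)/N_h$ is the module of $H$-invariants in $(A_h\otimes\cB)/\tilde N_h$. It is a direct summand of a free module, hence projective.
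\end{proof}

\begin{proof}[Proof of Theorem \ref{admth}]
Take $k$ from Lemma \ref{nilp}. The conclusion of that lemma does not refer to $\kk$, so we may now shrink $\kk$ and assume that $\dim V^0\geq4k+4$.

Extend $\theta$ to a $\kk$-equivariant linear map $V\otimes V_*\to\gg$. For $o(\infty)$ and $sp(\infty)$ we use the same formula as for null pairs. For $sl(\infty)$ we put $\theta(v\otimes w)=v\otimes w-\langle v,w\rangle e$, where $e\in V^0\otimes V^0_*$ is a fixed element of trace $1$.

Give $V^0$ and $V_*^0$ degree $1$, and give $Q\otimes u_i$ and $Q_*\otimes u_i$ degree $i$. This defines a grading of $V\otimes V_*$ in degrees $\geq2$, with finite-dimensional components. The map $\theta$ does not raise degrees and is a non-zero scalar on $\gg$. So it maps $(V\otimes V_*)_{\leq d}$ onto $\gg_{\leq d}:=\gg\cap(V\otimes V_*)_{\leq d}$. By (\ref{product}),
\begin{equation}\label{comm}
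[\gg_{\leq d},\gg_{\leq d'}]\subset\gg_{\leq d+d'-2}.
\end{equation}

Let $M_n$ be the span of the vectors $\theta(t_1)\cdots\theta(t_l)m$, where $l\geq0$ and the $t_j\in V\otimes V_*$ are homogeneous of total degree at most $n$. These spaces are finite-dimensional and exhaust $M$. By (\ref{comm}), sending $t_1\cdots t_l$ to the class of $\theta(t_1)\cdots\theta(t_l)m$ defines a graded surjection
$$\phi:\Sym(V\otimes V_*)\to\gr M.$$
It intertwines multiplication by a homogeneous $t\in V\otimes V_*$ with the symbol of $(\theta(t),\deg t)$.

Since $\kk m=0$ and $\theta$ is $\kk$-equivariant, $\kappa_{ab}$ acts on $\theta(t_1)\cdots\theta(t_l)m$ through the $t_j$ by the Leibniz rule. On $V\otimes V_*$ it is the sum of a component of degree $a-b$, induced by $u_b\mapsto u_a$, and a component of degree $b-a$. Extend the first component to a derivation $\partial_{ab}$ of $\Sym(V\otimes V_*)$. Then $\kappa_{ab}M_n\subset M_{n+a-b}$, and $\phi$ intertwines $\partial_{ab}$ with the symbol of $(\kappa_{ab},a-b)$. In particular, $\ker\phi$ is a graded ideal stable under all $\partial_{ab}$.

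By (\ref{dec}), $\Sym(V\otimes V_*)$ is a polynomial algebra in finitely many variables of degree $2$, finitely many sequences of variables $y_{c,i}$ of degree $i+1$, and the variables
$$x^{\alpha\beta}_{ij}=(\alpha\otimes u_i)\otimes(\beta\otimes u_j)$$
of degree $i+j$. Here $\alpha$ and $\beta$ run over bases of $Q$ and $Q_*$. We claim that, for fixed $\alpha$ and $\beta$, the permanents (\ref{perm}) in the $x_{ij}^{\alpha\beta}$ lie in $\ker\phi$.

For $0\leq p\leq k$ put $v_p=\alpha\otimes u_{i_p}+a_p$ and $w_p=\beta\otimes u_{j_p}+b_p$, with $a_p\in V^0$ and $b_p\in V^0_*$. As $\dim V^0\geq4k+4$, the pairings among the $2k+2$ vectors $a_p,b_p$ can be prescribed arbitrarily, subject to the symmetry of the form. Choose them to cancel the pairings among the vectors $\alpha\otimes u_{i_p},\beta\otimes u_{j_p}$. Then $(\sum s_pv_p,\sum s'_pw_p)$ is a null pair for all scalars $s_p,s'_p$. Apply Lemma \ref{nilp} to it and take the coefficient of $s_0\cdots s_ks'_0\cdots s'_k$. This gives
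$$\sum_{\sigma,\tau}\theta(v_{\sigma(0)}\otimes w_{\tau(0)})\cdots\theta(v_{\sigma(k)}\otimes w_{\tau(k)})\,m=0,$$
the sum being over pairs of permutations. Put $n=\sum_p(i_p+j_p)$. The vectors $a_p,b_p$ have degree $1$, while $i_p,j_p\geq2$. So the class of the left-hand side in $M_n/M_{n-1}$ is $(k+1)!$ times the image of the permanent. The claim follows.

Thus $\gr M$ is a quotient of the algebra $\cA$ obtained from $\Sym(V\otimes V_*)$ by setting all these permanents equal to zero. Apply Lemma \ref{fft} to each of the $r^2$ pairs $(\alpha,\beta)$, giving $\xi_{ci}$ and $\eta_{ci}$ degree $i$. We get $\cA\simeq\cB^H$, with $\cB$ as in Lemma \ref{higman} and $H=GL(k)^{r^2}$, compatibly with the gradings and the $\partial_{ab}$. By Lemma \ref{higman}, $\{M_n\}$ is a Ritt filtration.
\end{proof}

\section{Integrability and noetherianity of $M^*$ for highest weight modules}

\begin{theo}\label{main}
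Let $M\in\Int_\gg$ have finite length, and let its simple subquotients be highest weight modules $L(\lambda^1),\dots,L(\lambda^p)$, possibly for different bases of $V$. The following are equivalent:

a) $M^*$ is integrable;

b) the weights $\lambda^1,\dots,\lambda^p$ are bounded;

c) $\Sym(M)$ is radically noetherian;

d) $M^*$ is noetherian.
\end{theo}

The step which is still missing is the following.

\begin{prop}\label{unbounded}
If $\lambda$ is not bounded, then $L(\lambda)^*$ is not noetherian.
\end{prop}

\begin{proof}
Order $\NN$ so that $\lambda$ is non-increasing, and let $B_n\subset G_n$ be the corresponding Borel subgroups. Choose distinct values $c_1,c_2,\dots$ of $\lambda$, none of which is its least value. Let $\mu^j$ be the weight with $\mu^j_i=1$ if $\lambda_i\geq c_j$, and $\mu_i^j=0$ otherwise. Each $\mu^j$ is dominant.

The weight $\lambda-\sum_{j\in J}\mu^j$ is dominant as well, for every finite set $J$. Indeed, if $\lambda_i\geq\lambda_{i'}$, then the interval $(\lambda_{i'},\lambda_i]$ contains at most $\lambda_i-\lambda_{i'}$ of the numbers $c_j$. For $o(\infty)$ and $sp(\infty)$, note also that the least value of $\lambda$ is left unchanged.

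The $\mu^j$ are the characteristic functions of distinct nested non-empty proper subsets of $\NN$, and $\lambda$ takes infinitely many values. Hence $\lambda,\mu^1,\mu^2,\dots$ are linearly independent modulo constant sequences.

For a dominant integral weight $\mu$ put
$$\Gamma_n(\mu)=\{f\in\CC[G_n]\ |\ f(gb)=\mu(b)f(g)\text{ for }g\in G_n,\ b\in B_n\}.$$
This is the space of sections of a line bundle on $G_n/B_n$. By the Borel--Weil theorem, sending $\xi$ to the function $g\mapsto\xi(gv_\mu)$ identifies $L_n(\mu)^*$ with $\Gamma_n(\mu)$. Thus $L(\mu)^*=\varprojlim\Gamma_n(\mu)$, where the transition maps are restrictions of functions and are surjective.

Let $X_n^j\subset\Gamma_n(\lambda)$ be the set of products $f'f''$ with $f'\in\Gamma_n(\mu^j)$ and $f''\in\Gamma_n(\lambda-\mu^j)$. It is $G_n$-stable. It is also closed, being the cone over the image of a morphism from a product of two projective spaces. Restriction maps $X^j_{n+1}$ to $X_n^j$. Therefore $X^j=\varprojlim X_n^j$ is an invariant closed subset of $L(\lambda)^*$. It suffices to show that
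\begin{equation}\label{strict}
X^1\cap\dots\cap X^l\not\subset X^{l+1}\quad\text{for all }l\geq1.
\end{equation}

Put $\nu=\lambda-\mu^1-\dots-\mu^l$. Choose $n\geq3$ such that $\nu,\mu^1,\dots,\mu^{l+1}$ are linearly independent on $\hh_n$. The linear system of a non-zero dominant weight on $G_n/B_n$ has no base points, and its image has dimension at least two. By Bertini's theorem its general member is reduced and irreducible. So we can choose $f_0\in L(\nu)^*$ and $f_j\in L(\mu^j)^*$, $1\leq j\leq l$, whose restrictions to $G_n$ define prime divisors on $G_n/B_n$.

The product $f_0f_1\cdots f_l$ lies in $X^1\cap\dots\cap X^l$. If it lay in $X^{l+1}$, a sum of some of these $l+1$ prime divisors would have class $\mu^{l+1}$ in the Picard group of $G_n/B_n$. As this group is the weight lattice, that contradicts linear independence. This proves (\ref{strict}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
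By (\ref{crit}), $M^*$ is integrable if and only if all $L(\lambda^j)^*$ are. The weights of $L_{n'}(\lambda)$ lie in the convex hull of the Weyl group orbit of $\lambda$. If $\lambda$ is bounded, it follows that $L(\lambda)$ has finitely many $\hh_n$-weights for each $n$, so $L(\lambda)^*$ is integrable. If $\lambda$ is not bounded, then the coroot of $\varepsilon_1-\varepsilon_2$ has the infinitely many eigenvalues $\lambda_i-\lambda_{i'}$, $i\neq i'$, on $L(\lambda)$, so $L(\lambda)^*$ is not integrable. Thus a) is equivalent to b).

By Example \ref{adm} a) and Theorem \ref{admth}, b) implies c). Clearly c) implies d). Since d) passes to subquotients, it implies b) by Proposition \ref{unbounded}.
\end{proof}

Recall from [PS] the category $\lind_\gg$ of those $M$ for which both $M$ and $M^*$ are integrable and of finite Loewy length.

\begin{corollary}
For $M\in\lind_\gg$, the space $M^*$ is noetherian if and only if $M$ has finite length.
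\end{corollary}

\begin{proof}
The simple subquotients of $M$ are simple tensor modules [PS, Theorem 6.12]. So Theorem \ref{main} applies when $M$ has finite length. Conversely, let $M^*$ be noetherian. Passing to annihilators in $M^*$, we see that the submodules of $M$ satisfy the ascending chain condition. Hence each of the finitely many layers of the socle filtration has finite length.
\end{proof}

Here is a consequence in finite-dimensional geometry. For $k=1$, the case of Grassmannians is due to [DE] and that of spinor varieties to [CDEST]. We follow their way of deducing it from noetherianity.

\begin{corollary}
For all $k,s\geq1$ there is a number $d$ with the following property. Let $Y$ be any Grassmannian, Lagrangian Grassmannian or spinor variety, embedded by the $k$-th power of the ample generator of its Picard group. Then the $s$-th secant variety of $Y$ is defined set-theoretically by equations of degree at most $d$.
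\end{corollary}

\begin{proof}
For $sl(\infty)$ let $\lambda$ take each of the two values $k,0$ infinitely often. For $sp(\infty)$ let $\lambda=(k,k,\dots)$. For $o(\infty)$, with a basis without $e_0$, let $\lambda=(\frac k2,\frac k2,\dots)$. For a finite set $I\subset\NN$ with $|I|\geq3$, define $\gg_I$ and $L_I\subset L(\lambda)$ in the same way as $\gg_n$ and $L_n(\lambda)$. Let $Y_I\subset L_I^*$ be the cone over the closed orbit, and let $X_I$ be the cone over its $s$-th secant variety. All but finitely many of the varieties in question occur in this way.

For $I\subset J$, the space $L_I$ is the top eigenspace in $L_J$ of a diagonal element of $\gg_J$ commuting with $\gg_I$. Indeed, take the diagonal entry at $j\in J\setminus I$ to be $1$ if $\lambda_j>0$ and $-1$ if $\lambda_j=0$, take the entries at $I$ to be $0$, and subtract a scalar in type A. So $L_I^*$ is both a quotient and a subspace of $L_J^*$. The inclusion maps $Y_I$ into $Y_J$. The projection is a limit of rescaled elements of a one-parameter subgroup, so it maps $Y_J$ into $Y_J\cap L_I^*=Y_I$. Both maps are linear, hence they preserve the secant cones too.

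It follows that $X=\varprojlim X_I$ is an invariant closed subset of $L(\lambda)^*$ with $X\cap L_I^*=X_I$. By Theorem \ref{main}, $X$ is the zero set of a finitely generated $\gg$-submodule of $\Sym(L(\lambda))$. Its elements have bounded degree, and their restrictions to $L_I^*$ define $X_I$.
\end{proof}

\begin{example}\label{counter}
a) Let $\gg=sl(\infty)$ and $\lambda=(0,-1,-2,\dots)$. Then $L(\lambda)$ has finite-dimensional weight spaces, so it belongs to the semisimple category of [PS, Theorem 3.7]. Its dual is not noetherian.

b) A cyclic module with integrable dual need not have noetherian dual. Let $\gg=o(\infty)$ act by left multiplication on the even Clifford algebra $M$ of $V$. This module is generated by $1$. Over each $\gg_n$ it is a sum of spinor modules, so $M^*$ is integrable by (\ref{crit}). But $M$ contains infinitely many non-zero orthogonal idempotents, and hence an infinite direct sum of non-zero submodules.
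\end{example}

\section{The infinite powers of $M^*$}

Let $\mathfrak S$ be the group of finitary permutations of $\NN$. It acts on $M^{\oplus\NN}$ and on its dual $(M^*)^\NN$, commuting with $\gg$.

\begin{theo}\label{powers}
Let $M$ be an admissible module or, more generally, a Ritt module. Then the $\mathfrak S$-stable radical $\gg$-ideals of $\Sym(M^{\oplus\NN})$ satisfy the ascending chain condition. In particular, the $\mathfrak S$-stable invariant closed subsets of $(M^*)^\NN$ satisfy the descending chain condition.
\end{theo}

Put $S=\Sym(M)$. A \emph{$\gg$-field} is a $\gg$-algebra which is a field. We need the following consequence of Theorem \ref{basis}.

\begin{lemma}\label{strat}
Let $R$ be a radically noetherian $\gg$-algebra which is a domain, and let $C$ be a quotient of $R\otimes S$ by a $\gg$-ideal. There are $0\neq\rho\in R$ and finitely many $C$-algebras $C_1,\dots,C_q$, flat over $R$, with the following property. Every homomorphism of $\gg$-algebras from $C$ to a $\gg$-field which does not kill $\rho$ factors through some $C_j$.
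\end{lemma}

\begin{proof}
The kernel of such a homomorphism is a prime $\gg$-ideal, so we may assume that $C=(R\otimes S)/I$ with $I$ radical. By Theorem \ref{basis} a) and noetherian induction, we may assume that the lemma holds for all larger radical $\gg$-ideals. We may also assume $C\neq0$.

If $ab\in I$ with $a,b\notin I$, then each homomorphism kills $\{I,a\}$ or $\{I,b\}$, and we combine the data for these two ideals. If $I$ is prime and $I\cap R\neq0$, we take $0\neq\rho\in I\cap R$ and $q=0$. In the remaining case, Theorem \ref{basis} b) gives $h\notin I$ with $C_h$ flat over $R$. Each homomorphism factors through $C_h$ or kills $\{I,h\}$, so we add $C_h$ to the data for $\{I,h\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{powers}]
Write $\Sym(M^{\oplus\NN})=\bigcup_nS^{\otimes n}$, and suppose that $J_1\subsetneq J_2\subsetneq\dots$ are $\mathfrak S$-stable radical $\gg$-ideals. Choose $f_l\in J_{l+1}\setminus J_l$. By Lemma \ref{raud} a), some prime $\gg$-ideal contains $J_l$ but not $f_l$. Its residue field $K_l$ is a $\gg$-field. Let $c_{l,i}:S\to K_l$ be the homomorphism given by the $i$-th tensor factor. We regard elements of $S^{\otimes n}$ as functions of $n$ such homomorphisms. Then
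\begin{equation}\label{bad}
f_l(c_{l,1},c_{l,2},\dots)\neq0,
\end{equation}
while $f_j(c_{l,i_1},c_{l,i_2},\dots)=0$ whenever $j<l$ and $i_1,i_2,\dots$ are distinct.

Fix a non-principal ultrafilter on the set of indices $l$; the words ``almost all'' will refer to it. Let $K$ be the ultraproduct of the $K_l$, with the coordinatewise action of $\gg$, and let $\Omega$ be the ultrapower of $\NN$. Each $\omega=(\omega_l)\in\Omega$ gives a homomorphism of $\gg$-algebras $c_\omega=(c_{l,\omega_l}):S\to K$. For every $j$ we have
\begin{equation}\label{vanish}
f_j(c_{\omega^1},c_{\omega^2},\dots)=0\quad\text{for all distinct }\omega^1,\omega^2,\ldots\in\Omega.
\end{equation}

For a finite set $\Sigma\subset\Omega$, let $\fa_\Sigma\subset K\otimes S$ be the ideal of elements which vanish at all $c_\omega$ with $\omega\notin\Sigma$. It is a radical $\gg$-ideal, and it grows with $\Sigma$. By Theorem \ref{basis} a), $K\otimes S$ is radically noetherian. So we can choose $\Sigma$ such that $\fa:=\fa_\Sigma$ does not change when $\Sigma$ is enlarged, and we can write $\fa=\{F\}$ with $F$ finite.

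The ideal $\fa$ is defined by linear conditions over the subfield generated by all $c_\omega(S)$. Hence $F$ can be chosen with coefficients in this subfield. After clearing denominators and enlarging $\Sigma$, we have $F\subset R\otimes S$, where $R\subset K$ is the subalgebra generated by the $c_\omega(S)$ with $\omega\in\Sigma$. This is a quotient of $S^{\otimes\Sigma}$, which is radically noetherian by Theorem \ref{basis} a). So $R=S^{\otimes\Sigma}/\{F'\}$ with $F'$ finite.

Let $C$ be the quotient of $R\otimes S$ by the ideal generated by $U(\gg)F$. By Lemma \ref{raud} a), the kernel of $K\otimes_RC\to(K\otimes S)/\fa$ consists of nilpotent elements. Take $\rho,C_1,\dots,C_q$ as in Lemma \ref{strat}. For almost all $l$ the following hold:

(i) the indices $\omega_l$, $\omega\in\Sigma$, are distinct;

(ii) the $c_{l,\omega_l}$, $\omega\in\Sigma$, induce a homomorphism $\psi_l:R\to K_l$ with $\psi_l(\rho)\neq0$;

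(iii) for every index $i$ other than these $\omega_l$, the map $\psi_l\otimes c_{l,i}:R\otimes S\to K_l$ factors through $C$.

Here (i) is clear. For (ii) it suffices that the finite set $F'$ is killed and that a fixed lift of $\rho$ is not. Suppose that (iii) fails for almost all $l$. Choosing an offending index for each such $l$, we get an element $\omega\notin\Sigma$ such that some member of $F$ does not vanish at $c_\omega$. This is impossible, since $F\subset\fa$.

Fix one $l$ satisfying (i)--(iii). Take $n>|\Sigma|$ so large that $f_l\in S^{\otimes n}$ and $\omega_l\leq n$ for $\omega\in\Sigma$, and put $t=n-|\Sigma|$. Separating the factors with indices $\omega_l$, write $S^{\otimes n}=S^{\otimes\Sigma}\otimes S^{\otimes t}$. Let $f$ be the image of $f_l$ in $R\otimes S^{\otimes t}$. By (\ref{vanish}), $f$ vanishes at $(c_{\omega^1},\dots,c_{\omega^t})$ for all distinct $\omega^1,\dots,\omega^t\notin\Sigma$.

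Any element of $((K\otimes S)/\fa)^{\otimes_Kt}$ with this vanishing property is zero. Indeed, write it as $\sum_b g_b\otimes e_b$, where the $e_b\in(K\otimes S)/\fa$ are linearly independent, and fix $\omega^1,\dots,\omega^{t-1}$. Since adding these points to $\Sigma$ does not change $\fa$, all $g_b$ vanish at $(c_{\omega^1},\dots,c_{\omega^{t-1}})$. Then $g_b=0$ by induction on $t$. It follows that $f$ is nilpotent in $K\otimes_RC^{\otimes_Rt}$.

By (ii), (iii) and Lemma \ref{strat}, the evaluation of $f_l$ in (\ref{bad}) factors through some algebra $C'=C_{j_1}\otimes_R\dots\otimes_RC_{j_t}$. This algebra is flat over $R$, so it embeds in $K\otimes_RC'$. Hence $f$ is nilpotent in $C'$, and its image in the field $K_l$ is zero. This contradicts (\ref{bad}).
\end{proof}

\begin{corollary}
The conditions of Theorem \ref{main} are also equivalent to the descending chain condition for $\mathfrak S$-stable invariant closed subsets of $(M^*)^\NN$. In particular, infinite powers of half-spin varieties are noetherian under $\mathfrak S\times Spin(\infty)$, as conjectured in [Da].
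\end{corollary}

\begin{proof}
Condition b) implies the chain condition by Example \ref{adm} a) and Theorem \ref{powers}. The chain condition implies d), since $X\mapsto X^\NN$ preserves strict inclusions.
\end{proof}

We end with a question which our method does not settle. Is $M^*$ noetherian for \emph{every} simple $M\in\Int_\gg$ with integrable dual? Theorems \ref{admth} and \ref{main} answer it for admissible modules and for highest weight modules. Example \ref{counter} b) shows that ``simple'' cannot be replaced by ``cyclic''.

\bigskip

\textbf{References}

\medskip
\begingroup
\setlength{\parindent}{0pt}
\setlength{\parskip}{4pt}

[AH] M. Aschenbrenner, C. Hillar, Finite generation of symmetric ideals, Trans. Amer. Math. Soc. 359 (2007), 5171--5192.

[CDDEF] C. Chiu, A. Danelon, J. Draisma, R. Eggermont, A. Farooq, Sym-Noetherianity for powers of GL-varieties, Algebra Number Theory 19 (2025), 2091--2118.

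[CDEST] C. Chiu, J. Draisma, R. Eggermont, T. Seynnaeve, N. Tairi, Topological Noetherianity of the infinite half-spin representations, Forum Math. Sigma 13 (2025), e75.

[C] D. E. Cohen, On the laws of a metabelian variety, J. Algebra 5 (1967), 267--273.

[DPS] E. Dan-Cohen, I. Penkov, V. Serganova, A Koszul category of representations of finitary Lie algebras, Adv. Math. 289 (2016), 250--278.

[Da] A. Danelon, Topological Noetherianity for powers of algebraic representations, arXiv:2601.23186.

[DEP] C. De Concini, D. Eisenbud, C. Procesi, Young diagrams and determinantal varieties, Invent. Math. 56 (1980), 129--165.

[Dr1] J. Draisma, Finiteness for the $k$-factor model and chirality varieties, Adv. Math. 223 (2010), 243--256.

[Dr2] J. Draisma, Topological Noetherianity of polynomial functors, J. Amer. Math. Soc. 32 (2019), 691--707.

[DE] J. Draisma, R. Eggermont, Pl\"ucker varieties and higher secants of Sato's Grassmannian, J. Reine Angew. Math. 737 (2018), 189--215.

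[ES] R. Eggermont, A. Snowden, Topological noetherianity for algebraic representations of infinite rank classical groups, Transform. Groups 27 (2022), 1251--1260.

[Hi] G. Higman, Ordering by divisibility in abstract algebras, Proc. London Math. Soc. (3) 2 (1952), 326--336.

[HS] C. Hillar, S. Sullivant, Finite Gr\"obner bases in infinite dimensional polynomial rings and applications, Adv. Math. 229 (2012), 1--25.

[Ho] R. Howe, Remarks on classical invariant theory, Trans. Amer. Math. Soc. 313 (1989), 539--570.

[Ko] E. Kolchin, Differential Algebra and Algebraic Groups, Academic Press, 1973.

[LS] O. Le\'on S\'anchez, S. Sierra, A Poisson basis theorem for symmetric algebras of infinite-dimensional Lie algebras, arXiv:2008.02845.

[N] I. Nekrasov, Dual infinite wedge is $\mathrm{GL}_\infty$-equivariantly noetherian, arXiv:2008.09531.

[O] G. Olshanski, Unitary representations of infinite-dimensional pairs $(G,K)$ and the formalism of R. Howe, in Representation of Lie Groups and Related Topics, Gordon and Breach, 1990, 269--463.

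[PS] I. Penkov, V. Serganova, Categories of integrable $sl(\infty)$-, $o(\infty)$-, $sp(\infty)$-modules, Contemp. Math. 557 (2011), 335--357.

[PSt] I. Penkov, K. Styrkas, Tensor representations of classical locally finite Lie algebras, in Developments and Trends in Infinite-Dimensional Lie Theory, Progr. Math. 288, Birkh\"auser, 2011, 127--150.

[PeS] A. Petukhov, S. Sierra, Ideals in the enveloping algebra of the positive Witt algebra, arXiv:1710.10029.

[R] H. Raudenbush, Ideal theory and algebraic differential equations, Trans. Amer. Math. Soc. 36 (1934), 361--368.

\endgroup

\end{document}
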